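\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[shortlabels]{enumitem}

\newtheorem{Lthm}{Theorem}
\renewcommand{\theLthm}{\Alph{Lthm}}
\newtheorem{Lcor}[Lthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fH}{\mathfrak{H}}
\DeclareMathOperator{\Aut}{Aut}
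\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title{Regular foliations of codimension one and products with abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Brunella \cite{Bru97} classified the nonsingular holomorphic foliations on compact complex surfaces. On a projective surface of nonnegative Kodaira dimension there are two kinds. Those of the first kind are transversely hyperbolic. Those of the second kind become, on a finite \'etale cover, either linear on an abelian surface or \emph{turbulent}. A turbulent foliation lives on the product of an elliptic curve and another curve, and is defined by the sum of a holomorphic one-form from the first factor and a rational one-form from the second. Linear and turbulent foliations also make up Ghys's list of nonsingular codimension one foliations on complex tori \cite{Ghy96}. Does the same picture hold for codimension one foliations in every dimension?

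We show that it does, given the following case of the abundance conjecture:
\[
\text{a projective klt pair $(Y,\Delta)$ with $\kappa(K_Y+\Delta)=0$ has a good minimal model.} \tag{$\ast$}
\]
Throughout, a \emph{regular foliation} on a smooth variety $X$ is an integrable subbundle $\cF\subset T_X$ of corank one, and $N=T_X/\cF$ is its normal bundle. We write $\DD$ for the unit disc.

\begin{Lthm}\label{thm:main}
Let $\cF$ be a regular foliation on a smooth projective variety $X$ with $\kappa(X)\ge 0$. Assume $(\ast)$ in dimensions at most $\dim X-\kappa(X)$. After replacing $X$ by a finite \'etale cover, one of the following holds.
\begin{enumerate}[label={\upshape(\roman*)}]
\item $\cF$ is defined by a smooth morphism onto a curve of genus at least two.
\item $\cF$ is the pullback of the foliation $dt_1=0$ under a morphism $X\to\DD^m/\Gamma$, where $m\ge2$ and $\Gamma\subset\Aut(\DD)^m$ is a torsion-free irreducible lattice.
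\item There is a birational map $X\dashrightarrow A\times Z$, with $A$ an abelian variety, under which $\cF$ is defined by $\alpha+\beta$. Here $\alpha$ is a nonzero holomorphic one-form on $A$ and $\beta$ is a closed rational one-form on $Z$. If $K_X$ is nef, the map can be taken to be an isomorphism.
\end{enumerate}
The assumption $(\ast)$ can be dropped if $\kappa(X)\ge\dim X-3$, or if $X$ has maximal Albanese dimension.
\end{Lthm}

In particular, the classification is unconditional for all threefolds that are not uniruled. A proof of abundance in every dimension has recently been announced (see \cite{OAI26}). We do not use it, and keep $(\ast)$ as a hypothesis.

Earlier results in higher dimension impose a condition on $\cF$ or on $X$. Touzet treated foliations with trivial first Chern class \cite{Tou08} and those with pseudoeffective conormal bundle \cite{Tou16}; the alternative between (i) and (ii) is his. Druel \cite{Dru24} treated foliations with numerically projectively flat tangent bundle, and Figueredo \cite{Fig21} studied rationally connected threefolds. Cascini and Spicer \cite{CaS26} have developed a minimal model program for regular foliations with a classification in view.

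When $N$ is trivial, $\cF$ is defined by a holomorphic one-form without zeros. Then $X$ is not of general type, by Popa and Schnell \cite{PS14}. In this case the splitting in (iii) is known. Chen, Church and Hao \cite{CCH23} obtained it when the Kodaira dimension is as large as possible, and Church \cite{Chu24} and Hao, Wang and Zhang \cite{HWZ24} did so in the presence of a good minimal model; see \cite{Pit26} for K\"ahler manifolds. Theorem~\ref{thm:main} produces the abelian factor without assuming that $X$, or any cover of it, has a holomorphic one-form. This gives a topological obstruction.

\begin{Lcor}\label{cor:pi1}
In the situation of Theorem~\ref{thm:main}, a subgroup of finite index in $\pi_1(X)$ either surjects onto $\mathbb{Z}$ or has a Zariski dense representation in $\mathrm{PSL}_2(\mathbb{R})$. In particular $\pi_1(X)$ is infinite.
\end{Lcor}

For foliations defined by morphisms, this recovers the theorem of Viehweg and Zuo \cite{VZ01} that such an $X$ has no smooth morphism onto $\PP^1$. Our second theorem, which is a step towards the first, does not depend on $(\ast)$.

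\begin{Lthm}\label{thm:sign}
If $\cF$ is a regular foliation on a smooth projective variety that is not uniruled, then $N$ or $N^{-1}$ is nef.
\end{Lthm}

The two proofs use different tools. When neither bundle is nef, the Zariski decomposition of $N$ yields two equivariant maps from the universal cover to $\PP^1$, and comparing them shows that $X$ is uniruled (\S3). When $N$ is nef, we work with the Iitaka fibration of a divisor numerically equivalent to $K_X+cN$. A twisted form of the argument of Popa and Schnell shows that its fibers are not tangent to $\cF$. Integrability then forces the induced one-forms on the fibers to have constant periods, and a holonomy computation shows that the resulting closed form lives on an \'etale cover. The last step, which makes an abelian variety acting on the fibers constant, adapts \cite[\S\S3--4]{CCH23}. We do not classify regular foliations on uniruled varieties.

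\textbf{Conventions.} We work over $\C$. A \emph{fibration} is a surjective morphism with connected fibers. We often write line bundles additively, and $\equiv$ denotes numerical equivalence. We use the covering constructions of Bloch--Gieseker and Kawamata \cite[\S4.1]{Laz04} freely.

\section{Classes of square zero}

Let $X$ be a smooth projective variety of dimension $n$ with universal cover $\widetilde X$, and let $\cF$ be a regular foliation on $X$. Our theorems are clear for curves, so we assume $n\ge2$. We fix a very ample divisor $H$ and put
\[ \deg L=L\cdot H^{n-1},\qquad (L\cdot L')=L\cdot L'\cdot H^{n-2}. \]
The foliation is defined by a nowhere vanishing form $\omega\in H^0(X,\Omega^1_X\otimes N)$. A \emph{chart} is a local submersion $z$ to $\C$ whose fibers are tangent to $\cF$. In a chart, $dz$ generates $N^{-1}\subset\Omega^1_X$. The following example shows the two ways in which $N$ can have positive degree.

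\begin{example}\label{ex:basic}
Let $C=\DD/\Gamma$ be a smooth projective curve of genus $g\ge2$. If $\alpha\ne0$ is a holomorphic form on an elliptic curve $E$ and $\beta$ is any rational form on $C$, then $\alpha+\beta$ defines a regular foliation on $E\times C$. Its normal bundle is the pullback of the polar divisor of $\beta$, so it is nef. On the other hand, the ruled surface $(\DD\times\PP^1)/\Gamma$ carries the horizontal foliation. Here $N$ has degree $2$ on the ruling and degree $2-2g$ on the image of the diagonal of $\DD\times\DD$. Thus Theorem~\ref{thm:sign} fails for uniruled varieties.
\end{example}

\begin{lemma}[{compare \cite{Dru24}}]\label{lem:bott}
\leavevmode
\begin{enumerate}[label={\upshape(\arabic*)}]
\item We have $c_1(N)^2=0$ in $H^4(X,\C)$, and $N$ is numerically trivial on any subvariety of a leaf.
\item A $\Q$-divisor $L$ with $c_1(L)^2=0$ and $\deg L\ge0$ is pseudoeffective. If $\deg L=0$, then $L\equiv0$.
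\item If $\deg N\ge0$ and $\cF$ has a compact leaf, then $N$ is nef.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is Bott's vanishing theorem. The transition functions of $N$ are functions of $z$, so they are constant along leaves, and their logarithmic derivatives are all multiples of $dz$.

In (2), the case of degree zero is the Hodge index theorem. Suppose $\deg L>0$, and let $\mu\colon X'\to X$ be birational with $X'$ smooth and projective. By the index theorem, $\mu^*L\cdot H_1\cdots H_{n-1}\ne0$ for all ample classes $H_i$ on $X'$. This number is positive when every $H_i$ is close to $\mu^*H$, hence it is always positive. So $L$ is pseudoeffective by \cite{BDPP13}.

For (3), let $W$ be a compact leaf. Then $W|_W=N|_W\equiv0$, so the index theorem gives $N\equiv cW$ with $c\ge0$. Such a class is nef.
\end{proof}

By an \emph{equivariant map} we mean a holomorphic map $\tau\colon\widetilde X\to\PP^1$ that is equivariant for a representation $\rho\colon\pi_1(X)\to\mathrm{PSL}_2(\C)$, called its monodromy. The bundle $\tau^*K_{\PP^1}$ descends to a line bundle $Q_\tau$ on $X$, and $d\tau$ is a section of $\Omega_X^1\otimes Q_\tau^{-1}$. Bott's theorem on the associated flat $\PP^1$-bundle gives $c_1(Q_\tau)^2=0$. The canonical bundle of $\PP^1\times\PP^1$ is equivariantly isomorphic to minus twice the diagonal. So if $\tau\ne\tau'$ have the same monodromy and $D$ is the divisor on $X$ where they agree, then
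\begin{equation}\label{eq:diag}
Q_\tau+Q_{\tau'}=-2D.
\end{equation}

We will need two consequences of nonabelian Hodge theory.

\begin{lemma}[Simpson]\label{lem:simpson}
Let $Q$ be a line bundle with $c_1(Q)^2=0$ and $\deg Q>0$, and let $\eta$ be a nonzero section of $\Omega_X^1\otimes Q^{-1}$. Then there is an equivariant map $t\colon\widetilde X\to\DD$, with monodromy in $\Aut(\DD)$, such that $Q\cong Q_t$ and $\eta=dt$. In particular $\eta$ is integrable and $Q$ is nef. Moreover, $Q$ has positive degree on every subvariety on which $t$ is not locally constant.
\end{lemma}

\begin{proof}
Give $Q\oplus\cO_X\oplus Q^{-1}$ the Higgs field that maps each summand to the next by $\eta$. The proper nonzero saturated invariant subsheaves are $Q^{-1}$ and $\cO_X\oplus Q^{-1}$, so this Higgs bundle is stable. Its Chern classes vanish. By \cite[Thm.~1 and \S8]{Sim88} it has a harmonic metric, and by uniqueness this metric is induced by a metric on $Q$. The flatness equations are then the Maurer--Cartan equations of $\Aut(\DD)$, and $t$ is the period map. For the last assertions, pull back the Poincar\'e metric.
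\end{proof}

\begin{lemma}\label{lem:CS}
Let $\tau$ be an equivariant map with monodromy $\rho$ and $\deg Q_\tau>0$. After replacing $X$ by a finite \'etale cover, one of the following holds.
\begin{enumerate}[label={\upshape(\alph*)}]
\item There is a fibration $g\colon X\to C$ onto a curve such that $\rho$ is trivial and $\tau$ is constant on a general fiber.
\item There is a morphism $\psi\colon X\to\fH=\DD^m/\Gamma$, with $m$ and $\Gamma$ as in Theorem~\ref{thm:main}, such that, up to a M\"obius transformation, $\rho$ is the first component of $\psi_*$ and $\tau=t_1\circ\widetilde\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Selberg's lemma we may assume that $\rho$ lifts to $\mathrm{SL}_2(\C)$. If $\rho$ were not Zariski dense, a subgroup of finite index would fix a point of $\PP^1$. This contradicts \eqref{eq:diag} on the corresponding cover, with $\tau'$ constant.

By \cite[Thm.~2]{CoS08}, a Zariski dense representation either factors projectively through an orbifold curve or is pulled back from a tautological representation on a polydisc Shimura stack. In the first case, let $g$ be the Stein factorization. Then $\tau$ descends to a morphism from a general fiber to $\PP^1$, and this morphism is constant because $Q_\tau$ is nef.

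In the second case, pass to a torsion-free lattice. A tautological representation is either unitary or conjugate to the projection onto a factor $\Aut(\DD)$, which we take to be the first. If it were unitary, the round metric would give $\deg Q_\tau\le0$. So $\tau'=t_1\circ\widetilde\psi$ has monodromy $\rho$, and $\deg Q_{\tau'}\ge0$. By \eqref{eq:diag}, $\tau=\tau'$. If $m=1$ we are in case (a).
\end{proof}

\section{Normal bundles that are not nef}

In this section we assume that $\deg N>0$ and that $N$ is not nef. We will see that $X$ then resembles the ruled surface of Example~\ref{ex:basic}. By Lemma~\ref{lem:bott}, $N$ is pseudoeffective and \emph{no divisor is invariant under $\cF$}. Let $\Sigma$ be a very general surface cut out by $n-2$ members of $|H|$.

\begin{lemma}\label{lem:zariski}
There is a decomposition $N=P+J$ into $\Q$-divisors, with $J$ effective and nonzero, that restricts to the Zariski decomposition of $N|_\Sigma$. We have $(P\cdot P)=-(J\cdot J)>0$, and
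\[ H^i\bigl(X,\cO_X(-kN+\lfloor kJ\rfloor)\bigr)=0\qquad\text{for } i\le1,\ k\ge1. \]
\end{lemma}

\begin{proof}
Let $N=P_\sigma+N_\sigma$ be the divisorial Zariski decomposition \cite[Ch.~III]{Nak04}. The class $P_\sigma$ is a limit of movable classes, so $P_\sigma|_\Sigma$ is nef. Hence the negative part of $N|_\Sigma$ is at most $N_\sigma|_\Sigma$. The components of $N_\sigma$ restrict to distinct integral curves, so this negative part is $J|_\Sigma$ for a $\Q$-divisor $J\le N_\sigma$. It is determined by intersection numbers, so it does not depend on $\Sigma$.

Suppose $J=0$. Then $N|_\Sigma$ is nef of square zero, so it is orthogonal to $P_\sigma$ and to each component $W$ of $N_\sigma$. The index theorem gives $P_\sigma\equiv cN$ with $c\ge0$. If $c=0$, then $N\equiv N_\sigma$. Since $c_1(N)^2=0$, the index theorem on $W$ gives $N|_W\equiv0$ for each $W$. Thus $N$ is nef, contrary to our assumption.

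If $c>0$, then $N$ is a limit of classes, each represented by two effective $\Q$-divisors $G,G'$ without common components. Choose a curve $C$ with $N\cdot C<0$, and choose $\ell$ with $T_X(\ell H)$ globally generated. If an integral effective divisor $G_0$ has multiplicity $e$ along $C$, the leading term of its equation is a nonzero section of $\Sym^e\Omega_X^1\otimes\cO_X(G_0)$ on the normalization of $C$. Therefore $G_0\cdot C+e\ell H\cdot C\ge0$. It follows that $\mult_CG$ and $\mult_CG'$ are bounded away from zero as the classes approach $N$. But their product is at most $(G\cdot G')$, which tends to $(N\cdot N)=0$. This contradiction shows that $J\ne0$. Hence $(P\cdot P)=-(J\cdot J)>0$.

On $\Sigma$, the divisor $kN-\lfloor kJ\rfloor+jH$ is the round-up of the nef and big divisor $kP+jH$, for every $j\ge0$. Its negative has no $H^0$ or $H^1$, by the vanishing theorem of Miyaoka and Sakai \cite[Thm.~5.1]{Sak84}, which needs no normal crossing hypothesis. This vanishing for all $j\ge0$ passes from a hyperplane section to the ambient variety, by the restriction sequence and descending induction on $j$. So it holds on $X$.
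\end{proof}

The next proof uses the classical description of transverse affine and projective structures by their cocycles; see \cite{LPT16} for background. We also use Bogomolov's theorem \cite{Bog78} that a line bundle with a nonzero map to the cotangent bundle of a smooth projective surface is not big.

\begin{prop}\label{prop:twomaps}
There are equivariant maps $z\ne\tau$ with the same monodromy such that $z$ is a submersion defining $\cF$ and $\deg Q_\tau>0$.
\end{prop}

\begin{proof}
\emph{Step 1: two cocycles.} Let $\tilde z=\gamma(z)$ denote a change of chart, and put $p=\gamma''/\gamma'$. An \emph{affine system} is a choice of a meromorphic function $u$ on each chart, and a \emph{projective system} is a choice of a meromorphic function $w$ on each chart, subject to the respective rules
\[ u=\gamma'\tilde u+p,\qquad w=(\gamma')^2\tilde w+p'-\tfrac12p^2. \]
The inhomogeneous terms are cocycles with values in $N^{-1}$ and $N^{-2}$. By Lemma~\ref{lem:zariski}, there are a unique affine system $u$ with poles bounded by $\lfloor J\rfloor$ and a unique projective system $w$ with poles bounded by $\lfloor2J\rfloor$.

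Let $v$ be any affine system, with polar divisor $G$. Then $G\ne0$, since otherwise $v\,dz$ would define a holomorphic connection on $N$. On each component $W$ of $G$, the leading term of $v$ is a nonzero section of $(G-N)|_W$. Hence
\begin{equation}\label{eq:leading}
((G-N)\cdot W)\ge0,
\end{equation}
with equality only if this section has no zeros.

We claim that $v=u$ if $(P\cdot W)=0$ for every component $W$ of $G$. Indeed, write $G-J=G_+-G_-$ with $G_\pm$ effective and without common components. Then \eqref{eq:leading} gives $(G_+\cdot G_+)\ge(G_-\cdot G_+)\ge0$. As $G_+$ is orthogonal to $P$, the index theorem forces $G_+=0$. So $G\le\lfloor J\rfloor$, and $v=u$ by uniqueness.

\emph{Step 2: a second foliation.} Put
\[ \eta=du-\bigl(\tfrac12u^2+w\bigr)\,dz. \]
The transformation rules give $\eta=\gamma'\tilde\eta$, and the poles of $\eta$ are bounded by $\lfloor2J\rfloor$. Thus $\eta$ is a section of $\Omega_X^1\otimes L^{-1}$, where $L=N-\lfloor2J\rfloor$. Since $u$ has a pole and no divisor is invariant, $dz\wedge\eta=dz\wedge du\ne0$.

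Let $R=P-J$, so that $L=R+\{2J\}$. We have $(R\cdot R)=0$ and $(R\cdot P)>0$, hence $\deg R>0$. We claim that $c_1(R)^2=0$. If $H_1,\dots,H_{n-2}$ are ample $\Q$-divisors close to $H$, then $R^2\cdot H_1\cdots H_{n-2}\le0$. Otherwise $L$ would be big on a general surface cut out by multiples of the $H_i$, against Bogomolov's theorem. So this multilinear function has a local maximum, equal to zero, at $(H,\dots,H)$. It is harmonic, so it vanishes identically. This proves the claim for $n\le3$. For $n\ge4$ it shows that $c_1(R)^2$ is primitive and that $R^4\cdot H^{n-4}=0$, and the claim follows from the Hodge--Riemann relations.

Choose a generically finite morphism $\pi\colon X'\to X$ from a smooth projective variety such that $\pi^*\{2J\}$ is integral. By Lemma~\ref{lem:bott}, $\pi^*R$ has positive degree, so Lemma~\ref{lem:simpson} applies to the composite $\pi^*R\to\pi^*L\to\Omega^1_{X'}$. Hence $\eta$ is integrable. Furthermore, any prime divisor along which $\eta$ vanishes is invariant under the foliation defined by $\eta$, because the period map is constant on a divisor above it.

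\emph{Step 3: $w$ is holomorphic.} The form $d\eta=dz\wedge(u\,du+dw)$ is divisible by both $dz$ and $\eta$. So $d\eta=v\,dz\wedge\eta$ for a meromorphic function $v$. Differentiating $\eta=\gamma'\tilde\eta$ shows that $v$ is an affine system.

Let $W$ be a prime divisor with $(P\cdot W)>0$. We show that $v$ has no pole along $W$. As $W$ is not a component of $J$, the functions $u$ and $w$ are holomorphic at its general point. So we may suppose that $dz\wedge\eta$ vanishes along $W$. Since $\omega$ has no zeros, $\eta=\lambda\omega$ along $W$ for a section $\lambda$ of $-(L+N)|_W$. But $L+N=2P+\{2J\}$ has positive degree on $W$. Hence $\lambda=0$, and $\eta$ vanishes along $W$. By Step 2, near a general point of $W$ we can write $\eta=ex^kdx$, where $e$ is a unit and $x$ is an equation of $W$. Then $v\,dz\wedge dx=d\log e\wedge dx$. Since $W$ is not invariant under $\cF$, the form $dz\wedge dx$ does not vanish there, and $v$ is holomorphic.

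Step 1 now gives $v=u$, that is, $dz\wedge dw=0$. So $w$ is a function of $z$. Its polar divisor is invariant, hence empty.

\emph{Step 4: the two maps.} Solving the Schwarzian equation, we obtain an atlas in which $w=0$. Its changes of chart are M\"obius transformations, so it has a developing map $z\colon\widetilde X\to\PP^1$.

Let $D\le J$ be the polar divisor of $u$, and put $Q=N-2D$. Now $\eta=du-\frac12u^2dz$ has poles bounded by $2D$, so it gives a nonzero map $Q\to\Omega_X^1$. We have $\deg Q\ge\deg R>0$, and $(Q\cdot Q)=4((D-N)\cdot D)\ge0$ by \eqref{eq:leading}. Bogomolov's theorem forces equality. Thus the leading term of $u$ has no zeros on $D$. In other words, $u$ is a holomorphic map to $\PP^1$ on each chart.

Put $\tau=z+2/u$. The rule for $u$ gives $\tilde\tau=\gamma(\tau)$ for every M\"obius transformation $\gamma$, as one checks for affine maps and for $\gamma(z)=1/z$. So $\tau$ is an equivariant map with the same monodromy as $z$. The two maps agree exactly along $D$, so $Q_\tau=Q$ by \eqref{eq:diag}.
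\end{proof}

\begin{prop}\label{prop:onefiber}
After a finite \'etale cover, a general point of $X$ lies on a smooth subvariety that has a surjective morphism to $\PP^1$ with at most one singular fiber.
\end{prop}

\begin{proof}
Keep $z$, $\tau$, $D$ and $Q=Q_\tau$ from Proposition~\ref{prop:twomaps}, and pass to the cover given by Lemma~\ref{lem:CS}. Let $T$ be the union of those components of the locus $dz\wedge d\tau=0$ that are not contained in $D$.

We first show that \emph{$\tau$ is locally constant on $T$}. Suppose this fails on a component $T_0$. Then $Q$ has positive degree on $T_0$ by Lemma~\ref{lem:simpson}, and so does $Q+N=2(Q+D)$. Along $T_0$ we have $d\tau=\lambda\,dz$ for a section $\lambda$ of $-(Q+N)|_{T_0}$. So $\lambda=0$ and $d\tau$ vanishes on $T_0$, a contradiction.

In case (a) of Lemma~\ref{lem:CS}, a general fiber $X_c$ of $g$ is therefore disjoint from $T$. The map $z$ descends to a morphism $X_c\to\PP^1$ that is submersive outside $D$. As $\tau$ is constant on $X_c$, the set $D\cap X_c$ is a single fiber of $z$, and we are done.

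In case (b), put $Y=\psi(X)$. Again $z$ descends to the fibers of $\psi$, and $\tau$ is constant on them. It suffices to show that, on a general fiber, $z$ has no critical point outside $D$. Isolated points of the fiber count as critical. Suppose this is false. Then there is a subvariety $W\not\subset D$ dominating $Y$ whose general point is such a critical point.

Let $\cP=(\DD^m\times\PP^1)/\Gamma$, where $\Gamma$ acts on $\PP^1$ through its first component. Let $y$ be the coordinate on $\PP^1$ and $D_0$ the divisor $y=t_1$. We have a morphism $\Psi=(\psi,z)\colon X\to\cP$ with $\Psi^*D_0=D$. The variety $M=\Psi(W)$ is generically finite over $Y$. At a general point $x\in W$ the rank of $d\Psi$ is $\dim Y$, so
\begin{equation}\label{eq:rank}
d\Psi(T_xX)=T_{\Psi(x)}M.
\end{equation}
The kernel of $dt_1$ in $T_\cP(-\log D_0)$ splits as $\cB=\cB_1\oplus\dots\oplus\cB_m$. Here $\cB_1=T_{\cP/\fH}(-D_0)$, and $\cB_i$ is spanned by $\partial/\partial t_i$ for $i\ge2$. Choose a resolution $M'\to M$ on which the preimage $D'$ of $D_0$ has simple normal crossings, and on which $T_M\cap\cB$ extends to a subbundle $\cT$ of the pullback of $\cB$. It has rank $r=\dim Y-1$. The projection $\cT\to\cB_1$ is a section $s$ of $\cE=\cT^\vee\otimes\cB_1$. We write $Q$ also for the line bundle spanned by $dt_1$, and compute $c_r(\cE)\cdot Q$ on $M'$ in two ways.

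\emph{The number is zero.} It is enough to show that $t_1$ is locally constant on the zero locus of $s$, since $c_r(\cE)$ is supported there. Consider first a point $q\in D'$ at which $dt_1$ is nonzero as a logarithmic form. Near $q$, the kernel of $dt_1$ in $T_{M'}(-\log D')$ is a subbundle that maps into $\cT$. Its fiber at $q$ contains $x_1\partial/\partial x_1$, where $x_1$ is an equation of a component of $D'$. The form $d\log(y-t_1)$ is nonzero on this vector, so $s(q)\ne0$. The other points of $D'$ are critical for $t_1$ on the strata of $D'$, so $t_1$ is locally constant on them.

Now let $q\notin D'$. Choose a point $(x,q)$ in the component of $W\times_MM'$ that dominates $W$, and suppose $x\notin T$. Then $\ker d\tau$ is a subbundle near $x$. By \eqref{eq:rank} and continuity, $d\Psi$ maps its fiber at $x$ into $\cT_q$. As $dz$ is nonzero on this fiber, $s(q)\ne0$. The remaining points $q$ lie over $\Psi(T)$, where $t_1$ is locally constant.

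\emph{The number is positive.} The bundle $\cE$ is a quotient of $\cO\oplus\bigoplus_{i\ge2}\cB_i^\vee\otimes\cB_1$. Give $Q$ and $\cB_i^\vee$, for $i\ge2$, the Poincar\'e metrics. Give $T_{\cP/\fH}$ the $\Aut(\DD)$-invariant metric that is round over $t_1=0$. This determines a metric on $\cB_1$, since $\cB_1^{\otimes2}=T_{\cP/\fH}\otimes Q$ by \eqref{eq:diag}. Give $\cE$ the quotient metric.

The Chern form of $Q$ is a positive multiple of $\sqrt{-1}\,dt_1\wedge d\bar t_1$. So only the curvature of $\cE$ along the slices $t_1=\text{const}$ matters. Along a slice, the curvatures of $\cB_1$ and $\cB_i^\vee$ are positive multiples of $dy\wedge d\bar y$ and $dt_i\wedge d\bar t_i$. Passing to the quotient adds the term given by the second fundamental form. Hence the curvature of $\cE$ along a slice is a sum $\sum_a\xi_a\wedge\xi_a^*$, for $\cE$-valued $(1,0)$-forms $\xi_a$. Up to nonzero factors, these include $dt_i\otimes(dt_i|_\cT)$ for every $i\ge2$.

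By the computation of Bott and Chern \cite[\S5]{BC65}, the Chern form $c_r(\cE)$ along the slice is a positive multiple of the sum of the Hermitian squares of the forms $\xi_{a_1}\wedge\dots\wedge\xi_{a_r}$. So it is nonnegative. Since $M\to Y$ is generically finite, $r$ of the forms $dt_i$ give a basis of $\cT^\vee$ at a general point, and there the Chern form is positive. Thus $c_r(\cE)\cdot Q>0$, a contradiction.
\end{proof}

\section{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:sign}]
If $\deg N<0$, then $N^{-1}$ is nef by Lemma~\ref{lem:simpson}. If $\deg N=0$, then $N\equiv0$. Suppose $\deg N>0$ and $N$ is not nef. Pieloch \cite[Thm.~1.1]{Pie21} proved that a smooth projective variety with a morphism onto $\PP^1$ that is smooth away from one point is uniruled. So Proposition~\ref{prop:onefiber} shows that $X$ is uniruled.
\end{proof}

We turn to nef normal bundles. The main technical result is a version of \cite[Thm.~2.1]{PS14} for twisted forms. Its proof follows the strategy of that paper, and uses the Koszul complex as in \cite{Zha97}.

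\begin{theorem}\label{thm:twisted}
Suppose $N$ is nef. Let $\mu\colon X'\to X$ be a birational morphism and $\varphi\colon X'\to S$ a fibration, with $X'$ and $S$ smooth and projective. Suppose that
\[ \mu^*(K_X+cN)\equiv\varphi^*H_S+G, \]
where $c\in[0,1]$ is rational, $H_S$ is an ample $\Q$-divisor and $G$ is an effective $\Q$-divisor. Then a general fiber of $\varphi$ is not tangent to $\cF$.
\end{theorem}

\begin{proof}
Suppose that the general fibers are tangent.

\emph{Step 1: descending $\omega$.} Take a subvariety of $X'$ that is generically finite over $S$, and a sufficiently high resolution $S_0$ of it. By flattening, we may assume that the normalized main component $Y_0$ of $X'\times_SS_0$ is equidimensional over $S_0$. Let $f_0\colon Y_0\to S_0$ and $\pi_0\colon Y_0\to X$ be the projections, and $j$ the tautological section of $f_0$. Let $N_0$ and $\omega_0$ be the pullbacks of $N$ and $\omega$ under $\pi_0\circ j$.

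Along a general fiber, the pullback of a chart $z$ is locally a function on $S_0$. It follows that $\pi_0^*\omega=h\,f_0^*\omega_0$, for a rational section $h$ of $\pi_0^*N\otimes f_0^*N_0^{-1}$ that has vertical divisor and satisfies $j^*h=1$. Every fiber of $f_0$ maps into a leaf, for otherwise the map $(f_0,z\circ\pi_0)$ would be open at some point. So $\operatorname{div}(h)$ is numerically trivial on all fibers. By Zariski's lemma and equidimensionality, it is the pullback of a $\Q$-divisor on $S_0$. Restricting to $j$ shows that this divisor is zero. Thus $h$ identifies $(\pi_0^*N,\pi_0^*\omega)$ with the pullback of $(N_0,\omega_0)$.

\emph{Step 2: a section.} On $S_0$, write the pullback of $H_S$ as an ample $\Q$-divisor $H_0$ plus an effective one, and absorb the latter into $G$. Take a finite cover $S_1\to S_0$, with $S_1$ smooth, on which $H_0-cN_0$ is numerically equivalent to a line bundle $L$. Let $N_1$ and $\omega_1$ be the pullbacks of $N_0$ and $\omega_0$. Then $L+kN_1$ is ample for all $k\ge1$.

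Choose a smooth projective variety $Y$, generically finite over a main component of $Y_0\times_{S_0}S_1$, on which $G$ becomes integral. Let $\pi\colon Y\to X$ and $f\colon Y\to S_1$ be the projections. There is a numerically trivial line bundle $U$ on $Y$ such that the pullback of $G$ is the divisor of a section of $\pi^*\Omega_X^n\otimes f^*L^{-1}\otimes U$. The bundle $V=U\oplus U^{-1}$ is unitary flat and has a real structure. We obtain a nonzero section
\[ \sigma\in H^0(Y,\Omega_Y^n\otimes f^*L^{-1}\otimes V) \]
that comes from $\pi^*\Omega_X^n$.

Let $\mathcal K$ be the complex with $\Omega_Y^p\otimes\pi^*N^{p-n}\otimes f^*L^{-1}\otimes V$ in degree $p-n$, and with differential $\pi^*\omega\wedge$. It receives a map from the complex formed in the same way with $\pi^*\Omega_X^p$. That complex is exact, because $\omega$ has no zeros. Therefore \emph{the class of $\sigma$ in $\mathbb H^0(Y,\mathcal K)$ is zero}.

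\emph{Step 3: the class is nonzero.} Put $\cS=\Sym T_{S_1}$. Consider the complex of graded $f^*\cS$-modules
\[ \mathcal C=\bigl[f^*\cS_{\bullet-n}\to\Omega_Y^1\otimes f^*\cS_{\bullet-n+1}\to\dots\to\Omega_Y^n\otimes f^*\cS_\bullet\bigr]\otimes V \]
in degrees $-n,\dots,0$, with differential induced by $df$. We use two results on polarizable real Hodge modules \cite{Sai88,Sai90}; see also \cite{PS13}. First, Laumon's formula and Saito's strictness and decomposition theorems give
\[ Rf_*\mathcal C\cong\bigoplus_i(\gr^F\mathcal M_i)[-i] \]
in the derived category of graded $\cS$-modules, for Hodge modules $\mathcal M_i$ on $S_1$. With our grading, $\mathcal G=\gr^F\mathcal M_0$ vanishes in negative degrees and $\mathcal G_0=f_*(\Omega_Y^n\otimes V)$. Second, the complexes $(\mathcal G\otimes^{\mathbf L}_\cS\cO_{S_1})_k=\gr^F_k\DR\mathcal M_0$ have no hypercohomology in negative degrees after twisting by the inverse of an ample line bundle. This is Saito's vanishing theorem.

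The form $\omega_1$ makes $\cR=\bigoplus_{k\ge0}N_1^k$ a graded $\cS$-algebra. Put
\[ \mathcal G^{(k)}=(\mathcal G\otimes^{\mathbf L}_\cS\cR)_k\otimes N_1^{-k}\otimes L^{-1}. \]
The ideal of elements of positive degree in $\cR$ is $N_1\otimes\cR_{\bullet-1}$. So there are distinguished triangles
\[ \mathcal G^{(k-1)}\to\mathcal G^{(k)}\to\gr_k^F\DR\mathcal M_0\otimes(L\otimes N_1^k)^{-1}\xrightarrow{+1}. \]
By Saito's vanishing theorem, $\mathbb H^0(\mathcal G^{(k-1)})\to\mathbb H^0(\mathcal G^{(k)})$ is injective for $k\ge1$. Hence the element $\sigma$ of $\mathbb H^0(\mathcal G^{(0)})=H^0(\mathcal G_0\otimes L^{-1})$ has nonzero image in $\mathbb H^0(\mathcal G^{(n)})$. By the projection formula,
\[ Rf_*\mathcal K\cong(Rf_*\mathcal C\otimes^{\mathbf L}_\cS\cR)_n\otimes N_1^{-n}\otimes L^{-1}. \]
This has $\mathcal G^{(n)}$ as a direct summand, compatibly with the maps from degree zero. So the class of $\sigma$ is nonzero, contradicting Step 2.
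\end{proof}

To apply Theorem~\ref{thm:twisted} we need an effective divisor. We find one by Bogomolov's method of examining the stability of a rank two extension.

\begin{lemma}\label{lem:effective}
If $N$ is nef and $\kappa(X)\ge0$, then $N+mK_X$ is numerically equivalent to an effective $\Q$-divisor for some integer $m\ge0$.
\end{lemma}

\begin{proof}
We may assume $\deg N>0$. The cocycle $(\gamma''/\gamma')\,dz$ attached to the changes of chart defines an extension
\[ 0\to\cO_X\to E\to N\to0. \]
It does not split, since $N$ has no holomorphic connection. We have $c_1(E)^2=c_2(E)=0$.

Suppose $E$ is not stable with respect to $H$. A saturated line subsheaf of degree at least $\frac12\deg N$ has the form $N-D$, with $D$ effective and nonzero. From $c_2(E)=0$ we get $((N-D)\cdot D)\le0$. So $M=N-2D$ satisfies $(M\cdot M)\ge0$ and $\deg M\ge0$, while $(M\cdot N)=-2(D\cdot N)\le0$. By the index theorem $M$ is proportional to $N$. Then so is $D$, and we can take $m=0$.

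Suppose $E$ is stable. Then it is projectively unitary flat \cite{UY86}. The subbundle $\cO_X$ gives an equivariant map $\zeta$, with monodromy in $\mathrm{PU}(2)$, such that $Q_\zeta=-N$. If the monodromy is not dense, a subgroup of finite index fixes a point of $\PP^1$. By \eqref{eq:diag}, $N$ is then numerically equivalent to an effective divisor on an \'etale cover, and we push forward.

If the monodromy is dense, let $F_0$ be a very general fiber of a resolved Iitaka fibration of $X$. The image of $\pi_1(F_0)$ is normal in $\pi_1(X)$. Its image in $\mathrm{PU}(2)$ is virtually abelian, as is every linear quotient of the fundamental group of a variety of Kodaira dimension zero \cite[Thms.~5.1 and 7.8]{Cam04}. Since $\mathrm{PU}(2)$ is simple, this image is trivial. So $N|_{F_0}=\zeta^*\cO_{\PP^1}(2)$ has sections. Therefore $N$ becomes effective after adding the pullback of an ample divisor from the Iitaka base, and hence after adding a multiple of $K_X$.
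\end{proof}

\begin{prop}\label{prop:closed}
Let $\mu\colon X'\to X$ be a birational morphism and $\varphi\colon X'\to S$ a fibration, with $X'$ and $S$ smooth and projective. Suppose that a very general fiber $F$ has $\kappa(F)=0$ and $\mu^*N|_F\equiv0$, and is not tangent to $\cF$. Then on a finite \'etale cover of $X$, the foliation is defined by a closed rational one-form $\Theta$ without zeros. The restriction of $\Theta$ to each component of the preimage of $F$ is holomorphic and nonzero.
\end{prop}

\begin{proof}
By \cite[Thm.~1]{Kaw81}, every connected finite \'etale cover of $F$ has surjective Albanese map. So no such cover maps onto a curve of genus at least two, and on such a cover two holomorphic one-forms with zero wedge product are proportional.

\emph{Step 1: $N$ is torsion on $F$.} The bundle $\mu^*N|_F$ comes from a unitary character $\chi$, and $\omega|_F$ gives a nonzero class in $H^1(F,\C_\chi)$. A character of infinite order with nonzero $H^1$ comes from a fibration onto a hyperbolic orbifold curve \cite{Bea92,Sim93,Cam01}. We have just excluded this, so $\chi$ has finite order.

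Hence, over a dense open subset of $S$, there is a connected finite \'etale cover $Y^\circ$ of the corresponding part of $X'$ on which $N$ is trivial. Shrinking and taking the Stein factorization, we get a smooth projective fibration $f\colon Y^\circ\to S^\circ$. We may regard $\omega$ as a regular one-form on $Y^\circ$ that is nonzero on every fiber.

\emph{Step 2: constant periods.} The restriction $\omega_s$ to a fiber $Y_s$ is closed. Let $\partial$ be a local vector field on $S^\circ$ and $\xi$ a local lift of it. The form $\theta_s=(\iota_\xi d\omega)|_{Y_s}$ does not depend on the lift, so it is a global holomorphic form on $Y_s$. By Cartan's formula it represents the Gauss--Manin derivative $\nabla_\partial[\omega_s]$. Contracting $\omega\wedge d\omega=0$ with $\xi$ gives $\omega_s\wedge\theta_s=0$, so $\theta_s$ is a constant multiple of $\omega_s$.

Thus the classes $[\omega_s]$ span a local subsystem of rank one in $R^1f_*\C$. Such a subsystem has finite monodromy \cite[Cor.~4.2.8]{Del71}. After a further \'etale cover we may assume that it is trivial and that $Y^\circ$ is Galois over its image in $X'$. By the global invariant cycle theorem \cite[Thm.~4.1.1]{Del71}, a flat generator is the restriction of a holomorphic one-form on a smooth compactification of $Y^\circ$. So there is an invertible regular function $e$ on $S^\circ$ such that $\Theta=\omega/e$ has constant periods on the fibers.

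The forms $\theta_s$ attached to $\Theta$ are holomorphic and exact, hence zero. So $d\Theta$ is killed by vertical vectors. Contracting $\Theta\wedge d\Theta=0$ with a vertical vector gives $d\Theta=0$.

A Galois conjugate of $\Theta$ equals $\Theta$ times an invertible function on $Y^\circ$. This function is constant on the fibers. It is also constant on the leaves, because both forms are closed. As the fibers are not tangent to $\cF$, it is constant. Consequently a power $\Theta^r$ descends to a rational section of $N^{-r}$ on $X$, whose divisor pulls back to a divisor on $X'$ that misses $F$.

\emph{Step 3: no ramification.} Since $\Theta$ is closed, in each chart $\Theta^r$ is a function of $z$ times $dz^r$. So every component $W$ of its divisor is a compact leaf. Distinct leaves are disjoint, so $\mu^*W$ misses $F$.

The holonomy group of $W$ is infinite. Otherwise, by Reeb stability, all nearby leaves would be compact and homologous to multiples of $W$. Their pullbacks to $X'$ would be numerically trivial on the general fibers of $\varphi$. One that meets such a fiber would have to contain it, and the fibers would be tangent to $\cF$.

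Let $-ra$ be the order of $\Theta^r$ along $W$. We claim that $a$ is a positive integer. If not, there is a transverse coordinate $z$ in which $\Theta=d(z^{1-a})$. A holonomy germ $h$ preserves $\Theta^r$, so $h(z)^{1-a}=\varepsilon z^{1-a}+b$ with $\varepsilon^r=1$. Comparing exponents gives $b=0$. Hence $h(z)=\lambda z$ with $\lambda^{r(1-a)}=1$, and the holonomy group is finite. This proves the claim.

All orders of $\Theta^r$ are therefore negative multiples of $r$. The cover of $X$ obtained by extracting its $r$-th root is \'etale, and $\Theta$ has no zeros on it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose first that $\deg N<0$. By Lemma~\ref{lem:simpson}, $\cF$ is defined by an equivariant submersion $t\colon\widetilde X\to\DD$, to which we apply Lemma~\ref{lem:CS}. Case (b) gives (ii). In case (a), each fiber of $g$ is a multiple of a leaf, and $N^{-1}$ is the pullback of the canonical bundle of the orbifold base. This orbifold is therefore hyperbolic, so it has a finite orbifold \'etale cover by a curve of genus at least two. The normalized base change is \'etale over $X$ and smooth over that curve, which gives (i).

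Now let $\deg N\ge0$. Since $X$ is not uniruled, $N$ is nef by Theorem~\ref{thm:sign}. Choose an effective $D\equiv N+mK_X$ by Lemma~\ref{lem:effective}. As $\kappa(X)\ge0$, the Iitaka fibration of $K_X+\epsilon D$ does not depend on the rational number $\epsilon>0$. Resolve it by $\mu\colon X'\to X$ and $\varphi\colon X'\to S$, and take $\epsilon\le1$ so small that $(X',\epsilon\mu^*D)$ is klt. Theorem~\ref{thm:twisted} applies with $c=\epsilon/(1+\epsilon m)$. So a very general fiber $F$ is not tangent to $\cF$.

We have $\dim F\le n-\kappa(X)$ and $\kappa(F)=\kappa(K_F+\epsilon\mu^*D|_F)=0$. By $(\ast)$, the divisor
\[ K_F+\epsilon\mu^*D|_F\equiv(K_F+\epsilon m\,\mu^*K_X|_F)+\epsilon\mu^*N|_F \]
has numerical dimension zero. The first summand is $\Q$-linearly equivalent to an effective divisor and the second is nef, so $\mu^*N|_F\equiv0$. Thus Proposition~\ref{prop:closed} applies. We replace $X$ by the resulting cover, and $\varphi$ by the Stein factorization of the induced map. The class of $\Theta|_F$ is invariant under monodromy. So there is a holomorphic one-form $\alpha_0$ on $X$ with $\alpha_0|_F=\Theta|_F\ne0$. The closed form $\Theta-\alpha_0$ vanishes on general fibers, hence is the pullback of a closed rational form on $S$.

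It remains to split off an abelian variety. Let $K=\C(S)$. By $(\ast)$, $F$ has a good minimal model. So the generic fiber of $\varphi$ has a good minimal model $F_K$ over $K$ \cite[Thm.~2.12]{HX13}. The Albanese map of such a model becomes a product after an isogeny \cite[Thm.~8.3]{Kaw85}. Hence the abelian variety $\Aut^0(F_K)$ acts transitively on the Albanese torsor of $F_K$. The morphism $F_K\to\Alb(X)_K$ is equivariant for a homomorphism $\Aut^0(F_K)\to\Alb(X)_K$. Abelian subvarieties are rigid, so the image of this homomorphism is $B_K$ for some $B\subset\Alb(X)$. By transitivity, $\alpha_0|_B\ne0$.

By Poincar\'e reducibility, $\Aut^0(F_K)$ contains an abelian subvariety that maps to $B_K$ by an isogeny. That subvariety is also a quotient of $B_K$ by a finite subgroup. Every such subgroup is constant, so the subvariety is $A_K$ for a complex abelian variety $A$; this is the rigidity argument of \cite[\S3]{CCH23}. Thus $A$ acts birationally on $X$ over $S$, and the Albanese map of $X$ is equivariant for the isogeny $A\to B$.

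Choose a quotient $\Alb(X)\to B'$ such that $A\to B'$ is an isogeny. Replace $X$ by a component of the \'etale cover $X\times_{B'}A$. The diagonal action preserves this component, and the projection $X\to A$ is equivariant for translations. If $Z$ is a general fiber of the projection, the action gives a birational map $A\times Z\dashrightarrow X$. The pullback of $\alpha_0$ is the sum of a nonzero holomorphic form $\alpha$ on $A$ and a holomorphic form on $Z$. The map $A\times Z\dashrightarrow S$ factors through $Z$, so $\Theta-\alpha_0$ also comes from $Z$. Therefore $\Theta=\alpha+\beta$, as in (iii).

Suppose $K_X$ is nef. Then the elements of $A$ act by isomorphisms in codimension one, so $A$ acts on the N\'eron--Severi space. This action is constant on a dense open subset of $A$, hence trivial. So $A$ preserves an ample class and acts biregularly, as in \cite{Han87}. The map $A\times Z\to X$ is then an isomorphism.

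Finally, we used $(\ast)$ only for pairs on $F$ and on its \'etale covers. It is known in dimension at most three \cite{KMM94}. If $X$ has maximal Albanese dimension then so does $F$, and $(\ast)$ holds for these pairs by \cite{Fuj13}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pi1}]
If $\deg N<0$, the monodromy of the map $t$ above lies in $\Aut(\DD)\cong\mathrm{PSL}_2(\mathbb{R})$, and it is Zariski dense by the proof of Lemma~\ref{lem:CS}. Otherwise a finite \'etale cover of $X$ surjects onto a nonzero abelian variety, so it has positive first Betti number.
\end{proof}

\begin{remark}
The form $\beta$ in (iii) cannot in general be chosen holomorphic. Since $\Theta$ has no zeros, $N$ is the line bundle of its polar divisor on the \'etale cover. So $\Theta$ is holomorphic exactly when $N\equiv0$, and the turbulent foliations of Example~\ref{ex:basic} show that poles of any order occur.
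\end{remark}

\end{document}
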